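\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{demo}{\noindent{\bf Proof:}}{\hfill$\square$\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\em #2}\par\smallskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\renewcommand{\S}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SAF}{\operatorname{SAF}}

\title{Pure periodicity characterizes torus branched coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
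\maketitle

\begin{abstract}
\noindent We show that a translation surface is purely periodic if and only if it is a torus branched covering, with no assumption on its homology. This answers a question of Monteil. More precisely, on a surface that does not cover a torus, only $o(L^2)$ cylinders of perimeter at most $L$ lie in purely periodic directions, and no better rate holds, even in $\mathcal H(2)$. The proof shows that, on every translation surface, a nontrivial algebraic condition on the periods is satisfied by a proportion zero of the cylinders. It also follows that completely periodic surfaces are completely algebraically periodic.

\medskip
\noindent{\em AMS classification: 37D40, 37C27, 32G15, 37E35.}
\end{abstract}

\section*{Introduction}

A {\em translation surface} $\S$ is a compact connected Riemann surface endowed with a nonzero holomorphic form $dx+i\,dy$. The periodic orbits of its geodesic flow are grouped in cylinders. The number of cylinders of perimeter at most $L$ has order $L^2$, by theorems of Masur (see \cite{Masur90}). We compare three properties of $\S$.

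\begin{description}
\item[Geometry] $\S$ is a {\em torus branched covering} if it has a branched covering map to a flat torus that is a translation in charts.
\item[Illumination] $\S$ has the {\em finite blocking property} if the geodesics joining any two given points can all be intercepted by a finite set of other points.
\item[Dynamics] A direction is {\em periodic} if its cylinders fill $\S$, and {\em purely periodic} if moreover their perimeters are commensurable. The surface is {\em purely periodic} if the direction of every cylinder is.
\end{description}

Monteil proved that each of these properties implies the next, and asked whether the last implies the first \cite{Monteil-pp}. He gave a positive answer for Veech surfaces \cite{Monteil-Veech}, in genus two \cite{Monteil-pp}, and for surfaces whose homology is generated by periodic orbits \cite{Monteil-hom}. This hypothesis can fail: on the Eierlegende Wollmilchsau, which has genus three, the periodic orbits span only a plane (see \cite[Section 4]{FreedmanLucas}).

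Leli\`evre, Monteil and Weiss \cite{LMW} later proved that the first two properties are always equivalent. Their argument, based on \cite{EMM,Wright-cyl}, shows that $\S$ covers a torus when {\em all the surfaces of its orbit closure} are purely periodic. To our knowledge, the question for a single surface has remained open. Its analogue with moduli in place of perimeters was recently settled by Gottlieb Fenves \cite{GottliebFenves}.

In this paper we remove the homological hypothesis, and we determine how many purely periodic directions are needed. Section \ref{s-background} collects the tools. Section \ref{s-count} proves a counting result, in which $\Per(\S)=\hol(H_1(\S,\Q))\subset\R^2$ is the finite dimensional $\Q$-vector space spanned by the absolute periods.

\medskip
\noindent{\bf Theorem \ref{th-count}.} {\em Let $\S$ be a translation surface and let $F$ be a nonzero polynomial on $\Per(\S)$. The number of cylinders $\C$ of perimeter at most $L$ such that $F(\hol(\C))=0$ is $o(L^2)$, uniformly over the polynomials $F$ of bounded degree.}
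\medskip

Bounds of this kind were obtained by Pardo \cite{Pardo} for linear conditions coming from two dimensional symplectic subbundles of the Hodge bundle, and by Artigiani and Pardo \cite{ArtigianiPardo} on square-tiled surfaces of genus two. Theorem \ref{th-count} holds on every surface and involves no averaging over $L$. It does not use equidistribution of large circles in the orbit closure. We rely instead on the monotonicity of the means of a superharmonic function.

In section \ref{s-classification} we deduce the classification. Let $N_{pp}(\S,L)$ be the number of cylinders of perimeter at most $L$ whose direction is purely periodic.

\medskip
\noindent{\bf Theorem \ref{th-equivalence}.} {\em For every translation surface $\S$, the following are equivalent:
\begin{enumerate}
\item $\S$ is a torus branched covering;
\item $\S$ has the finite blocking property;
\item $\S$ is purely periodic;
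\item in some nonempty open arc of directions, every cylinder direction is purely periodic;
\item $\limsup_{L\to\infty}N_{pp}(\S,L)/L^2>0$.
\end{enumerate}}

The same section shows that the absolute periods of a completely periodic surface lie in a number field, up to a linear map (Theorem \ref{th-cp}). The last section proves that the threshold in assertion 5 is optimal.

\medskip
\noindent{\bf Theorem \ref{th-sharp}.} {\em Let $\varepsilon$ be a positive function tending to $0$ at infinity. There is a surface $\S\in\mathcal H(2)$ that is not a torus branched covering, whose purely periodic directions are dense, and such that $N_{pp}(\S,L)>\varepsilon(L)L^2$ for arbitrarily large $L$.}

\section{Background and tools}\label{s-background}

\subsection{Cylinders and periods}

Flat tori present no difficulty, so we assume that $\S$ has genus $g\geq2$, area one, and no removable singularity. Cylinders are maximal and oriented. The core curve of a cylinder $\C$ has a class $[\C]\in H_1(\S,\Z)$ and a holonomy $\hol(\C)=\int_{[\C]}(dx,dy)$, whose length is the perimeter. A cylinder persists under small deformations of the surface. On every surface the directions of cylinders are dense \cite{Masur86}.

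The surface $\S$ is a torus branched covering if and only if $\dim_\Q\Per(\S)=2$. Indeed, this equality means that $\Lambda=\hol(H_1(\S,\Z))$ is a lattice, and integration from a base point then gives a covering $\S\to\R^2/\Lambda$. The converse is clear.

\subsection{The $J$-invariant}

Kenyon and Smillie \cite{KenyonSmillie} attach to $\S$ an element $J(\S)\in\R^2\wedge_\Q\R^2$. It is the sum of the contributions of the cells in any cellular decomposition of $\S$ into planar polygons. A parallelogram with consecutive sides $v,w$, in counterclockwise order, contributes $2v\wedge w$. The determinant maps $J(\S)$ to twice the area, so $J(\S)\neq0$.

For $w\in\R^2$, let $\SAF(w)\in\R\wedge_\Q\R$ be the image of $J(\S)$ under $a\wedge b\mapsto\det(w,a)\wedge\det(w,b)$. The direction of $w\neq0$ is {\em algebraically periodic} if $\SAF(w)=0$. Periodic directions are algebraically periodic \cite[Theorem 21]{KenyonSmillie}.

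\subsection{Orbit closures}\label{ss-closures}

Let $G=SL(2,\R)$. As in \cite{Wright-field}, we replace the stratum of $\S$ by a finite cover that is a manifold. Let $\M$ be the closure of $G\S$. By \cite{EM} and \cite[Theorems 2.1 and 2.2]{EMM}, $\M$ is an affine invariant submanifold, and every closed $G$-invariant set is a finite union of such submanifolds. Up to scaling, these are connected immersed manifolds defined by real linear equations in the complex period coordinates.

We call a closed $G$-invariant set $\N\subsetneq\M$ {\em exceptional}. Such a set does not contain $\S$, and has real codimension at least two in $\M$. The self-intersection locus $\N_0$ of $\M$ is exceptional, and we put $\M^*=\M\setminus\N_0$. For every exceptional set $\N\supset\N_0$, the manifold $\M\setminus\N$ is connected and $\pi_1(\M\setminus\N,\S)\to\pi_1(\M^*,\S)$ is onto.

\subsection{Circles and horocycles}

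We write
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},$$
and $A_tf(X)=\frac1{2\pi}\int_0^{2\pi}f(g_tr_\theta X)\,d\theta$. Lebesgue measure is denoted by $|\cdot|$. For $|s|\leq1$ and $\theta=\arctan s$, the matrix $u_sr_\theta^{-1}$ is lower triangular. Hence there is a compact set $\Omega\subset G$ such that
\begin{equation}\label{e-compare}
g_tu_s\in\Omega\,g_tr_\theta\quad\text{for all }t\geq0,\qquad\text{while}\quad ds\leq2\,d\theta.
\end{equation}
This transfers upper bounds from circles to horocycle segments. We use two such bounds.

\begin{description}
\item[Nondivergence] Let $\N$ be exceptional (possibly empty), $K\subset\M\setminus\N$ compact and $\eta>0$. There is a compact set $K'\subset\M\setminus\N$ such that, for all $X\in K$ and $t\geq0$,
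\begin{equation}\label{e-nd}
|\{\theta\in[0,2\pi]:g_tr_\theta X\notin K'\}|\leq\eta,\qquad|\{s\in[-1,1]:g_tu_sX\notin K'\}|\leq\eta.
\end{equation}
Indeed, \cite[Proposition 2.13]{EMM} provides a function $f\geq1$ on $\M\setminus\N$ that is bounded on compact sets, has relatively compact sublevel sets, and satisfies $A_tf\leq\frac12f+b$ for some constant $b$ and all large $t$. Then Markov's inequality and \eqref{e-compare} give \eqref{e-nd}.

\item[Integrability] Let $n_\rho(X)$ be the number of cylinders of perimeter at most $\rho$ on $X$. There are $\rho>0$ and $p>1$ such that
\begin{equation}\label{e-int}
\sup_{t\geq0}\int_{-1}^1n_\rho(g_tu_s\S)^p\,ds<\infty.
\end{equation}
Indeed, let $\ell(X)$ be the length of a shortest saddle connection. Eskin and Masur \cite[Theorems 5.1, 5.2 and Lemma 5.5]{EskinMasur} prove that $n_\rho=O(\ell^{-5/4})$ for small $\rho$, and that $\sup_tA_t(\ell^{-3/2})(\S)<\infty$. By \eqref{e-compare}, we may take $p=6/5$.
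\end{description}

\subsection{Monodromy}\label{ss-monodromy}

Let $\Gamma$ be the image of $\pi_1(\M^*,\S)$ in $\Sp(H_1(\S,\Z))$. Let $V\subset H^1(\S,\CC)$ be the projection of the tangent space of the cone over $\M$ to absolute cohomology. It is $\Gamma$-invariant and contains the classes of $dx$ and $dy$. We need three facts.

\begin{description}
\item[(M1)] $V$ is defined over a number field $\mathbf k$. Its Galois conjugates $V_\sigma$, indexed by the embeddings $\sigma:\mathbf k\to\CC$, are in direct sum, and $H=\bigoplus_\sigma V_\sigma$ is defined over $\Q$ \cite[Theorem 1.5]{Wright-field}.
\item[(M2)] Each $V_\sigma$ is symplectic, and the image of $\Gamma$ is Zariski dense in $\Sp(V_\sigma)$ (\cite[Corollary 1.7]{Filip-zero}, see also \cite[Section 4.2]{EFW}).
\item[(M3)] Some $\phi\in\Gamma$ has a simple eigenvalue $\lambda$ on $H^1(\S,\CC)$, larger in modulus than all the others, whose eigenvector lies in $V$. One takes the monodromy of a closed $g_t$-orbit in $\M^*$; such orbits are dense \cite[Section 4]{Wright-field}.
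\end{description}

\subsection{The Hodge norm}\label{ss-hodge}

We identify $H_1$ and $H^1$ by Poincar\'e duality. A {\em tensor bundle} $E$ is a flat bundle built from $H^1$ and the trivial bundle by direct sums, tensor products and exterior powers. Let $m\geq1$ bound the degree of the tensors involved. The bundle $E$ inherits an integer lattice, a Hodge decomposition and a Hodge norm.

The group $G$ acts on pairs $(X,v)$, with $v$ in the fibre $E_X$, by parallel transport. We write $\|v\|_{hX}$ for the norm of $h(X,v)$. The norm is continuous, invariant under $SO(2)$, and satisfies $\|v\|_{hX}\leq\|h\|^m\|v\|_X$.

The disc $SO(2)\backslash G$ parametrizes a holomorphic family of Riemann surfaces through $X$, so $E$ pulls back to a variation of Hodge structures on it. In a holomorphic coordinate $z$, the flat connection is
\begin{equation}\label{e-vhs}
\nabla+B\,dz+B^*d\bar z,\qquad\text{with}\quad\nabla_{\bar z}B=0.
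\end{equation}
Here $\nabla$ preserves the Hodge metric and the Hodge decomposition, $B$ maps type $(p,q)$ to type $(p-1,q+1)$, and $B^*$ is its adjoint (see \cite[Section 4]{Simpson}). The norm of a flat section is real analytic.

\section{Few cylinders satisfy a given algebraic condition}\label{s-count}

We say that an integer tensor over a point of $\M^*$ is {\em wandering} if its monodromy orbit is infinite. This property is preserved by parallel transport in $\M^*$. We will see that many cylinders satisfying a polynomial equation would produce a wandering tensor whose norm does not grow, and that such tensors are rare.

\subsection{The monodromy orbit of a cylinder}

\begin{lem}\label{l-zariski}
Let $\Gamma'$ be a finite index subgroup of $\Gamma$, let $\gamma\in H_1(\S,\Z)$ have nonzero holonomy, and let $F$ be a nonzero polynomial on $\Per(\S)$. Then $F\circ\hol$ does not vanish identically on $\Gamma'\gamma$.
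\end{lem}

\begin{demo}
We first show that $\Gamma'$ is Zariski dense in the connected group $\prod_\sigma\Sp(V_\sigma)$. The Lie algebra $\mathfrak h$ of its Zariski closure is the same as for $\Gamma$. By (M2), it maps onto each simple factor $\mathfrak{sp}(V_\sigma)$.

Suppose that $\mathfrak h$ is not the whole product. By Goursat's lemma, its image in $\mathfrak{sp}(V_\sigma)\times\mathfrak{sp}(V_\tau)$ is the graph of an isomorphism, for some $\sigma\neq\tau$. Symplectic Lie algebras have no outer automorphism, so $V_\sigma$ and $V_\tau$ are isomorphic representations of the identity component of the closure. This component contains a power $\phi^n$, $n\geq1$, of the element given by (M3). Thus $\phi^n$ has the same characteristic polynomial on $V_\sigma$ and $V_\tau$. After applying an automorphism of $\CC$, we may assume that $V_\sigma=V$. Then $\lambda^n$ is an eigenvalue of $\phi^n$ on both $V$ and $V_\tau$, which contradicts (M3).

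Now view $\gamma$ as a linear form on $H$. It is nonzero on $V$ because $\hol(\gamma)\neq0$. Being rational, it is nonzero on every $V_\sigma$. A symplectic group is transitive on nonzero vectors, so $\Gamma'\gamma$ is Zariski dense in the dual space $H^*$. Finally, $H$ is rational and contains $dx$ and $dy$, so $\hol$ factors through the restriction $H_1(\S,\Q)\to H_\Q^*$. Hence $F\circ\hol$ comes from a nonzero polynomial on $H^*$.
\end{demo}

\subsection{Wandering tensors grow}

Fix a tensor bundle $E$. Put $\beta=1/(2m^2)$ and
$$w(X,v)=(1+\|v\|_X^2)^{-\beta}\in\,]0,1].$$
The operators $A_t$ act on functions of $(X,v)$. The next lemma is a variant of the subharmonicity of Hodge norms used by Forni \cite{Forni} and Filip \cite{Filip-ss}.

\begin{lem}\label{l-super}
The function $t\mapsto A_tw(X,v)$ is nonincreasing on $[0,\infty[$. If $A_1w(X,v)=w(X,v)$, then $\|v\|_{hX}$ does not depend on $h\in G$.
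\end{lem}

\begin{demo}
Consider the flat section $\xi=(1,v)$ of $\CC\oplus E$ over the disc, and $f=\|\xi\|^2=1+\|v\|^2$. By \eqref{e-vhs}, $\nabla_z\xi=-B\xi$ and $\nabla_{\bar z}\xi=-B^*\xi$. Therefore
$$f_z=-2\langle B\xi,\xi\rangle,\qquad f_{z\bar z}=2\|B\xi\|^2+2\|B^*\xi\|^2.$$
At a given point, let $e=\xi/\|\xi\|$ and $c=\langle Be,e\rangle$. Write $Be=ce+a$ and $B^*e=\bar ce+b$, with $a$ and $b$ orthogonal to $e$. Let $N$ be the self-adjoint operator equal to $(p-q)/2$ on type $(p,q)$. We have $\|N\|\leq m/2$ and $NB-BN=-B$, so
$$-c=\langle Be,Ne\rangle-\langle Ne,B^*e\rangle=\langle a,Ne\rangle-\langle Ne,b\rangle.$$
It follows that $|c|^2\leq\frac{m^2}2(\|a\|^2+\|b\|^2)$. Since $|f_z|^2=4f^2|c|^2$, we get
$$ff_{z\bar z}=f^2\left(4|c|^2+2\|a\|^2+2\|b\|^2\right)\geq(1+2\beta)|f_z|^2.$$
Hence $w=f^{-\beta}$ satisfies
$$w_{z\bar z}=-\beta f^{-\beta-2}\left(ff_{z\bar z}-(1+\beta)|f_z|^2\right)\leq-\beta^2f^{-\beta-2}|f_z|^2.$$
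So $w$ is superharmonic, and its means $A_tw$ over concentric circles are nonincreasing. If $A_1w=w$ at the centre, then $w$ is harmonic inside the corresponding circle. Then $f_z=0$ there, and $f$ is constant by analyticity.
\end{demo}

The following is an elementary counterpart of the theorem of the fixed part (compare \cite{Filip-ss}).

\begin{lem}\label{l-fixed}
For every $R>0$, the set
$$\N_R=\N_0\cup\Big\{X\in\M^*:\ \sup_{h\in G}\|v\|_{hX}\leq R\ \text{ for some wandering }v\in E_X\Big\}$$
is exceptional.
\end{lem}

\begin{demo}
This set is $G$-invariant. It is closed, because near a point of $\M^*$ only finitely many flat integer sections have norm at most $R$ somewhere. It remains to see that $\S\notin\N_R$.

Let $v\in E_\S$ be an integer tensor with $\sup_h\|v\|_{h\S}\leq R$. Let $Y$ be the closure of $G(\S,v)$ in the space of integer tensors over $\M^*$, which is a covering space of $\M^*$. The norm is at most $R$ on $Y$, so $Y\to\M^*$ is proper with finite fibres $Y_X$. Its image is closed and dense, so it is onto.

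As $Y$ is closed, we have $Y_{X'}\subset Y_X$ for $X'$ near $X$, in a flat trivialization. Hence the union of $\N_0$ and of the set where the cardinality of $Y_X$ is not minimal is an exceptional set $\N$. Over $\M\setminus\N$, the fibre $Y_X$ is locally constant. By subsection \ref{ss-closures}, the finite set $Y_\S$ is then $\Gamma$-invariant. It contains $v$, so $v$ is not wandering.
\end{demo}

\begin{prop}\label{p-escape}
Let $R,\eta>0$. There is an exceptional set $\N\supset\N_0$ with the following property. For every compact set $K\subset\M\setminus\N$ there is $T>0$ such that
$$|\{s\in[0,1]:\|v\|_{g_tu_sX}\leq R\}|\leq\eta$$
for all $t\geq T$, all $X\in K$ and all wandering $v\in E_X$.
\end{prop}

\begin{demo}
By \eqref{e-compare} and Markov's inequality, the measure in the statement is at most $c\,A_tw(X,v)$, where $c$ depends only on $R$ and $E$. Put $\eta'=\eta/(3c)$, and choose $R'>0$ with $(1+R'^2)^{-\beta}\leq\eta'$. We take $\N=\N_{R'}$.

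Given $K$, let $K'\subset\M\setminus\N$ be the compact set given by \eqref{e-nd} for $\eta'$. The set $Z$ of pairs $(X',v')$ with $X'\in K'$, $v'$ wandering and $\|v'\|_{X'}\leq R'$ is compact. By Lemma \ref{l-super}, the continuous function $w-A_1w$ is nonnegative everywhere. It is positive on $Z$, since $K'$ avoids $\N_{R'}$. So it is at least some $\delta>0$ on $Z$.

Fix $X\in K$ and a wandering $v\in E_X$. Let $\varphi(t)=A_tw(X,v)$, and let $q(t)$ be the proportion of angles $\theta$ such that $g_tr_\theta(X,v)\in Z$. For the other angles, either the surface is outside $K'$ or $w\leq\eta'$. Hence
\begin{equation}\label{e-phi}
\varphi(t)\leq q(t)+2\eta'.
\end{equation}
Every matrix $g_1r_\psi g_t$ belongs to $SO(2)\,g_\tau\,SO(2)$ for some $\tau\in[0,t+1]$. So $A_tA_1w(X,v)$ is an average of values of $\varphi$ on $[0,t+1]$, and it is at least $\varphi(t+1)$. This gives
$$\delta\,q(t)\leq A_t(w-A_1w)(X,v)\leq\varphi(t)-\varphi(t+1).$$
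Summing over the integers $t\geq0$, we get $\sum_tq(t)\leq1/\delta$. Let $T$ be an integer larger than $1/(\delta\eta')$; it does not depend on $X$ or $v$. Some integer $t<T$ satisfies $q(t)\leq\eta'$. By \eqref{e-phi} and monotonicity, $\varphi\leq3\eta'$ on $[T,\infty[$.
\end{demo}

\subsection{Counting}

\begin{thm}\label{th-count}
Let $\S$ be a translation surface and let $F$ be a nonzero polynomial on $\Per(\S)$. The number of cylinders $\C$ of perimeter at most $L$ such that $F(\hol(\C))=0$ is $o(L^2)$, uniformly over the polynomials $F$ of bounded degree.
\end{thm}

\begin{demo}
Let $d\geq1$ bound the degree. None of the constants below depends on $F$.

\step{1}{We reduce the count to a measure estimate, following \cite{EskinMasur}.}

Rotating $\S$ by multiples of $\pi/2$, it is enough to count the cylinders whose holonomy $(x,y)$ satisfies $-y<x\leq y$. For such a cylinder, put $s(\C)=-x/y\in[-1,1[$. Let $\rho$ and $p$ be as in \eqref{e-int}, and let $t_n=\frac n2\log2$. For $n\geq0$, let $\mathfrak C_n$ be the set of these cylinders such that
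$$F(\hol(\C))=0\qquad\text{and}\qquad\tfrac\rho2\,2^{(n-1)/2}<y\leq\tfrac\rho2\,2^{n/2}.$$
By summing a geometric series, it suffices to prove that $\#\mathfrak C_n=o(2^n)$.

On $g_{t_n}u_s\S$, a cylinder $\C\in\mathfrak C_n$ has holonomy $(2^{n/2}y(s-s(\C)),2^{-n/2}y)$. Its perimeter there is at most
\begin{equation}\label{e-length}
\tfrac\rho2\left(1+2^n|s-s(\C)|\right).
\end{equation}
For $s\in[-1,1[$ and $0\leq k\leq n$, let $I_k(s)$ be the half-open dyadic interval of length $2^{k-n}$ containing $s$. For an interval $I$, let $\mathfrak C(I)=\{\C\in\mathfrak C_n:s(\C)\in I\}$. Let $\mathcal B_n$ be the set of $s\in[-1,1[$ such that $\mathfrak C(I_0(s))\neq\emptyset$. By \eqref{e-length}, H\"older's inequality and \eqref{e-int},
$$\#\mathfrak C_n\leq2^n\int_{\mathcal B_n}n_\rho(g_{t_n}u_s\S)\,ds=O\big(2^n|\mathcal B_n|^{1-1/p}\big).$$
We fix $\eta>0$, and we prove that $|\mathcal B_n|\leq4\eta$ for large $n$.

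\step{2}{We attach a wandering tensor to each interval.}

Let $W=\bigoplus_{j=0}^dH_1(\S,\Q)^{\otimes j}$ and $D=\dim W$. Define the $\Gamma$-equivariant map
$$\nu:H_1(\S,\Q)\to W,\qquad\nu(\gamma)=(1,\gamma,\gamma^{\otimes2},\dots,\gamma^{\otimes d}).$$
There is a linear form $\widehat F$ on $W$ such that $F\circ\hol=\widehat F\circ\nu$. Let $E$ be the tensor bundle whose fibre at $\S$ is the exterior algebra of $W$.

When $\mathfrak C(I)\neq\emptyset$, let $U(I)\subset W$ be the span of the vectors $\nu([\C])$, $\C\in\mathfrak C(I)$. It is nonzero and contained in $\ker\widehat F$. Let $v(I)\in E_\S$ be a primitive integer vector on the line $\bigwedge^{\dim U(I)}U(I)$. It is unique up to sign.

The tensor $v(I)$ is wandering. Otherwise its stabilizer $\Gamma'$ would have finite index in $\Gamma$, and would preserve $U(I)$. Then $F\circ\hol$ would vanish on $\Gamma'[\C]$ for $\C\in\mathfrak C(I)$, in contradiction with Lemma \ref{l-zariski}.

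\step{3}{We choose scales $0=k_0<k_1<\dots<k_D$, independently of $n$.}

By \eqref{e-nd}, there is a compact set $K\subset\M$ such that $|\{s\in[-1,1]:g_tu_s\S\notin K\}|\leq\eta$ for all $t\geq0$. On $K$, the Hodge norm of the class of a closed curve is bounded by a constant times its length.

Suppose that $k_j$ has been chosen. For $s\in\mathcal B_n$, the tensor $v(I_{k_j}(s))$ has a nonzero integer multiple that is a wedge product of at most $D$ vectors $\nu([\C])$. By \eqref{e-length}, the cylinders involved have perimeter at most $\frac\rho2(1+2^{k_j})$ on $g_{t_n}u_s\S$. So there is $R_j$ such that, for all $n\geq k_j$ and $s\in\mathcal B_n$,
\begin{equation}\label{e-bounded}
g_{t_n}u_s\S\in K\quad\Longrightarrow\quad\|v(I_{k_j}(s))\|_{g_{t_n}u_s\S}\leq R_j.
\end{equation}
Let $\N^j$ be the exceptional set given by Proposition \ref{p-escape} for $R_j$ and $\eta/D$. Since $\S\notin\N^j$, \eqref{e-nd} gives a compact set $K_j\subset\M\setminus\N^j$ such that
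\begin{equation}\label{e-Kj}
|\{s\in[-1,1]:g_tu_s\S\notin K_j\}|\leq\eta/D\qquad\text{for all }t\geq0.
\end{equation}
Let $T_j$ be the time given by Proposition \ref{p-escape} for the compact set $K_j'=\bigcup_{\sigma\in[0,1]}u_{-\sigma}K_j$, which also avoids $\N^j$. We choose $k_{j+1}>k_j$ such that $t_{k_{j+1}}\geq T_j$.

\step{4}{We bound $|\mathcal B_n|$ for $n\geq k_D$.}

For $s\in\mathcal B_n$, the $D+1$ subspaces $U(I_{k_j}(s))$ are nested and have dimensions between $1$ and $D$. So two consecutive ones are equal. Let $Z_j$ be the set of $s\in\mathcal B_n$ such that $g_{t_n}u_s\S\in K$ and $U(I_{k_j}(s))=U(I_{k_{j+1}}(s))$. Then
$$|\mathcal B_n|\leq\eta+\sum_{j=0}^{D-1}|Z_j|.$$
Fix $j$ and put $k=k_{j+1}$. Consider a dyadic interval $I=[a,a+2^{k-n}[$ that meets $Z_j$, and the surface $X_I=g_{t_{n-k}}u_a\S$. For $s=a+2^{k-n}\sigma\in I$, we have
$$g_{t_{n-k}}u_s\S=u_\sigma X_I\qquad\text{and}\qquad g_{t_n}u_s\S=g_{t_k}u_\sigma X_I.$$

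If $X_I\notin K_j'$, then $g_{t_{n-k}}u_s\S\notin K_j$ for all $s\in I$. By \eqref{e-Kj}, such intervals have total length at most $\eta/D$.

Suppose that $X_I\in K_j'$. For $s\in Z_j\cap I$ we have $v(I)=\pm v(I_{k_j}(s))$, so $\|v(I)\|_{g_{t_k}u_\sigma X_I}\leq R_j$ by \eqref{e-bounded}. The tensor $v(I)$ is wandering and does not depend on $s\in I$. Proposition \ref{p-escape} therefore gives $|Z_j\cap I|\leq\frac\eta D|I|$.

The intervals have total length at most $2$. Hence $|Z_j|\leq3\eta/D$ and $|\mathcal B_n|\leq4\eta$.
\end{demo}

\section{The classification, without a homological condition}\label{s-classification}

\subsection{Purely periodic surfaces}

We need Masur's quadratic lower bound inside an arc of directions. We include the short argument.

\begin{lem}\label{l-arc}
For every nonempty open arc of directions there is $c>0$ such that, for large $L$, at least $cL^2$ cylinders of perimeter at most $L$ have their direction in this arc.
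\end{lem}

\begin{demo}
After a rotation, the arc contains the directions of the vectors $(x,1)$ with $|x|\leq2a$, for some $a\in\,]0,1]$. By \eqref{e-nd}, there is a compact set $K$ such that, for every $t\geq0$, the parameters $s\in[-a,a]$ with $g_tu_s\S\in K$ have measure at least $a$. Cylinders persist and their directions are dense. So, by compactness, there is $b$ such that every surface of $K$ has a cylinder of holonomy $(x',y')$ with $|x'|<y'<b$.

Each of these parameters $s$ thus gives a cylinder of $\S$ whose holonomy $(x,y)$ satisfies $0<y<be^t$ and $|s+x/y|<e^{-2t}$. A given cylinder arises from a set of parameters of measure at most $2e^{-2t}$. For large $t$, we obtain at least $ae^{2t}/2$ cylinders in the arc, of perimeter at most $3be^t$.
\end{demo}

Although periodic orbits need not generate the homology, they always account for the periods up to finite index.

\begin{cor}
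On every translation surface, the holonomies of the cylinders in any nonempty open arc of directions are Zariski dense in $\Per(\S)$. In particular, they generate a finite index subgroup of $\hol(H_1(\S,\Z))$.
\end{cor}

\begin{demo}
Compare Theorem \ref{th-count} with Lemma \ref{l-arc}.
\end{demo}

The next lemma is the first step of Monteil's proof of \cite[Theorem 1]{Monteil-hom}.

\begin{lem}\label{l-plane}
The holonomies of the cylinders in purely periodic directions span a $\Q$-vector space of dimension at most $2$.
\end{lem}

\begin{demo}
We may assume that there are two transverse purely periodic directions. Let $v$ be the holonomy of any cylinder in a purely periodic direction. The cylinders $\C_i$ in this direction have holonomies $q_iv$, with $q_i\in\Q$. Choose a transverse periodic direction. The saddle connections of the two directions cut $\S$ into parallelograms, edge to edge. Those contained in $\C_i$ have the same transverse side $w_i$, and their bases add up to $q_iv$. Hence
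$$J(\S)=\sum_i2q_iv\wedge w_i=v\wedge\sum_i2q_iw_i.$$
A nonzero decomposable bivector determines the plane spanned by its two factors. So $v$ lies in a $\Q$-plane that depends only on $J(\S)$.
\end{demo}

\begin{thm}\label{th-equivalence}
For every translation surface $\S$, the following are equivalent:
\begin{enumerate}
\item $\S$ is a torus branched covering;
\item $\S$ has the finite blocking property;
\item $\S$ is purely periodic;
\item in some nonempty open arc of directions, every cylinder direction is purely periodic;
\item $\limsup_{L\to\infty}N_{pp}(\S,L)/L^2>0$.
\end{enumerate}
\end{thm}

\begin{demo}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are due to Monteil \cite{Monteil-Veech,Monteil-pp}. The implication $(3)\Rightarrow(4)$ is trivial, and $(4)\Rightarrow(5)$ follows from Lemma \ref{l-arc}.

If $\S$ is not a torus branched covering, then $\dim_\Q\Per(\S)>2$. By Lemma \ref{l-plane}, some nonzero linear form on $\Per(\S)$ vanishes on all the cylinders in purely periodic directions. Theorem \ref{th-count} gives $N_{pp}(\S,L)=o(L^2)$. This proves $(5)\Rightarrow(1)$.
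\end{demo}

\subsection{What remains true without commensurability?}

Following \cite{LanneauNguyen}, a surface is {\em completely periodic} if every cylinder direction is periodic. It is {\em completely algebraically periodic} if the direction of every nonzero absolute period is algebraically periodic. Calta \cite{Calta} proved that these notions coincide in genus two. The quadratic case of Theorem \ref{th-count} gives one implication in every genus.

\begin{thm}\label{th-cp}
Suppose that the number of cylinders of $\S$ of perimeter at most $L$ in periodic directions is not $o(L^2)$; this holds if $\S$ is completely periodic. Then $\S$ is completely algebraically periodic. Moreover, after a linear change of coordinates, $\Per(\S)\subset\mathbb K^2$ for a number field $\mathbb K$ of degree at most $g$.
\end{thm}

\begin{demo}
The restriction of $\SAF$ to $\Per(\S)$ is a quadratic map over $\Q$, with values in a finite dimensional space. Each of its coordinates vanishes on the cylinders in periodic directions, so it is the zero polynomial by Theorem \ref{th-count}. This is the first assertion.

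Choose coordinates in which $(1,0)$ and $(0,1)$ belong to $\Per(\S)$. The slopes $0$, $1$ and $\infty$ are then algebraically periodic. By Calta and Smillie \cite[Theorem 1.1]{CaltaSmillie}, the algebraically periodic slopes form a set $\mathbb K\cup\{\infty\}$, where $\mathbb K$ is a number field of degree at most $g$. Let $(x,y)\in\Per(\S)$. If $y\neq0$, then $x/y$ and $(x+1)/y$ lie in $\mathbb K$, so $x$ and $y$ do. If $y=0$, we apply this to $(x,1)$.
\end{demo}

\section{Digression: a dense set of directions does not suffice}

Monteil \cite[Section 4]{Monteil-hom} gave a surface with two transverse purely periodic directions that does not cover a torus. A family of the same kind shows that Theorems \ref{th-count} and \ref{th-equivalence} admit no better rate.

\begin{thm}\label{th-sharp}
Let $\varepsilon$ be a positive function tending to $0$ at infinity. There is a surface $\S\in\mathcal H(2)$ that is not a torus branched covering, whose purely periodic directions are dense, and such that $N_{pp}(\S,L)>\varepsilon(L)L^2$ for arbitrarily large $L$.
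\end{thm}

\begin{demo}
Let $0<\alpha<1/2$. Cut the bottom side of the unit square, from left to right, into segments $e_1,e_2,e_3$ of lengths $\alpha,1-2\alpha,\alpha$. Cut the top side into $e_3,e_2,e_1$, and label both vertical sides $e_4$. Gluing by translations gives a surface $\S_\alpha\in\mathcal H(2)$, made of a single horizontal cylinder $\C_0$.

The $e_i$ form a basis of $H_1(\S_\alpha,\Z)$. We describe a cohomology class by its values on this basis. Since the polygon is an octagon with opposite sides glued, the cup product is
$$\int\mu\wedge\mu'=\sum_{i<j}(\mu_i\mu_j'-\mu_j\mu_i').$$
We have $[dy]=(0,0,0,1)$ and $[dx]=\xi+\alpha\kappa$, where $\xi=(0,1,0,0)$ and $\kappa=(1,-2,1,0)$. The formula shows that $\kappa$ is orthogonal to $\xi$ and to $[dy]$, hence also to $[dx]$. We call a cylinder $\C$ {\em neutral} if $\kappa([\C])=0$.

\step{1}{The direction of a neutral cylinder is purely periodic.}

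Let $\gamma$ be the class of a neutral cylinder. Its holonomy $(p,q)$ lies in $\Z^2$. If $q=0$, the cylinder is $\C_0$ up to orientation, and we are done. Otherwise, the flow lines in this direction are the leaves of $\omega=q\,dx-p\,dy$. The class of $\omega$ is $\omega_0+\alpha q\kappa$, where $\omega_0=q\xi-p[dy]$ is an integer class.

The classes $\omega_0$ and $\kappa$ are orthogonal and both vanish on $\gamma$. Together with the Poincar\'e dual of $\gamma$, they span an isotropic subspace of $H^1(\S_\alpha,\Q)$, which has dimension at most $2$. The dual of $\gamma$ is nonzero and vanishes on $\gamma^\perp$. So the restrictions of $\omega_0$ and $\kappa$ to $\gamma^\perp$ are linearly dependent over $\Q$.

Cut $\S_\alpha$ along a core curve of the cylinder. Closed curves in the resulting compact surface have their classes in $\gamma^\perp$. Hence the periods of $\omega$ on it lie in a group $c\Z$, with $c>0$. Integrating $\omega$ gives a map to $\R/c\Z$ that is constant on the leaves. Its fibres are finite unions of segments, so every leaf is closed or is a saddle connection. The direction is thus periodic. Its cylinders have holonomies with nonzero integer second coordinates, so their perimeters are commensurable.

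\step{2}{For rational $\alpha$, neutral cylinders have quadratic growth and dense directions.}

The surface $\S_\alpha$ is then square-tiled, so its Veech group contains a finite index subgroup $\Gamma_\alpha$ of $SL(2,\Z)$ \cite{GutkinJudge}. For every orientation preserving affine automorphism $f$, the cylinder $f(\C_0)$ is neutral. Indeed, $[\C_0]=e_1+e_2+e_3$, so
$$\kappa(f_*[\C_0])=\int f^*\kappa\wedge dy=\int\kappa\wedge(f^{-1})^*dy=0,$$
because $(f^{-1})^*dy$ is a combination of $dx$ and $dy$.

So every vector of $\Gamma_\alpha\cdot(1,0)$ is the holonomy of a neutral cylinder. Finitely many images of this orbit under $SL(2,\Z)$ cover the primitive vectors of $\Z^2$. It therefore has at least $c_\alpha L^2$ points of norm at most $L$, for some $c_\alpha>0$ and all large $L$. Its slopes are dense because $\Gamma_\alpha$ is a lattice, and neutrality does not depend on orientation.

\step{3}{We choose $\alpha$ by Baire's theorem.}

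When $\alpha$ varies slightly, a neutral cylinder persists with the same class, hence with the same holonomy. So the following conditions on $\alpha$ are open, for each integer $n$ and each nonempty open arc $I$:
\begin{itemize}
\item for some $L\geq n$, more than $\varepsilon(L)L^2$ neutral cylinders have perimeter at most $L$;
\item some neutral cylinder has its direction in $I$.
\end{itemize}
By Step 2, they hold for all rational $\alpha$. By Baire's theorem, some irrational $\alpha$ satisfies them for every $n$ and every $I$ in a countable basis of arcs. For this $\alpha$, the periods $(1,0)$, $(\alpha,0)$ and $(0,1)$ are independent over $\Q$, so $\S_\alpha$ does not cover a torus. Step 1 gives the two other properties.
\end{demo}

\section*{Conclusion}

Every translation surface $\S$ falls in exactly one of two cases.
\begin{itemize}
\item $\S$ is a torus branched covering, it has the finite blocking property, and all its cylinders lie in purely periodic directions.
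\item $\S$ does not cover a torus, it fails the finite blocking property, and the proportion of its cylinders that lie in purely periodic directions tends to zero.
\end{itemize}
In the second case, the convergence can be arbitrarily slow and the purely periodic directions can be dense. For completely periodic surfaces, Theorem \ref{th-cp} gives a necessary condition on the periods. We do not obtain a classification of these surfaces.

\end{document}
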